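\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\inte}{\mathrm{int}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

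\title[Symplectomorphism groups of blow-ups of the plane]{The homotopy type and homotopy Lie algebra of symplectomorphism groups of $n$--fold blow-ups of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anjos and Pinsonnault computed the rational homotopy Lie algebra of the symplectomorphism group of the $3$--point blow-up of the plane. We determine the full homotopy type of the group for the $n$--point blow-up: its classifying space is a moduli stack of complex surfaces. This holds for every symplectic form when $n\le 6$, for every non-monotone form when $n=7$, for all forms outside a one-parameter family when $n=8$, and under one linear inequality for arbitrary $n$. In particular, the Hamiltonian group of the monotone cubic surface is weakly contractible. When the capacities decrease rapidly, we describe the homotopy Lie algebra for every $n$. We also show that the comparison with complex surfaces fails for some form when $n=62$.
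\end{abstract}

\maketitle

\section{Introduction}

Let $\X_n=\CP^2\#\,n\overline{\CP}{}^2$, with homology basis $H,E_1,\dots,E_n$ and canonical class $K=-3H+\sum E_i$. For $n\ge3$, every symplectic form $\omega$ has, up to diffeomorphism and scale, a \emph{reduced} class
\[u=H-\sum c_iE_i,\qquad c_1\ge\dots\ge c_n>0,\quad c_1+c_2+c_3\le1 .\]
Let $G_u$ be the group of symplectomorphisms of $(\X_n,\omega)$ acting trivially on homology.

For $n\le2$ this group is understood through \cite{Gr,AM,AGK,ALP}. Anjos and Pinsonnault \cite{AP} computed the Lie algebra $\pi_*(G_u)\otimes\Q$, with the Samelson product, for $n=3$. Anjos and Eden \cite{AE} treated $n=4$ with $c_1=c_2$, and Evans \cite{Ev} found the homotopy type for monotone forms with $n\le5$. Anjos, K\k{e}dra and Pinsonnault identified spaces of symplectic balls in $\CP^2$ with spaces of point configurations, for at most four balls \cite{AKP1} and for total capacity less than $1$ \cite{AKP2}. For $n\le 9$ the homotopy type of $G_u$ is known to be constant on explicit chambers \cite{ALLP}. Finally, Li, Li and Wu \cite{LLW} computed $\pi_0(G_u)$ when $K\cdot u<0$, except for the forms of type $\mathbb E$, the first of which is the monotone form on the cubic surface $\X_6$.

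Let $\cM_u$ be the homotopy type of the moduli stack of complex surfaces whose homology is identified with that of $\X_n$ and on which $u$ is a K\"ahler class. Concretely, $\cM_u=E\Gamma\times_\Gamma V_u$ for a smooth variety $V_u$ and a connected reductive group $\Gamma$, both described in Section~\ref{s:model}. Put
\[\delta=-K\cdot u=3-\sum c_i,\qquad a_2=\min(c_2,\,1-c_1-c_2),\qquad a_i=c_i\quad(i\ge3).\]

\begin{thm}\label{main}
Let $u=[\omega]$ be reduced, $n\geq 3$, and assume either
\[\text{\rm(A)}\quad \delta>2a_2,\qquad\text{or}\qquad\text{\rm(B)}\quad n=8\ \text{ and }\ c_7<\tfrac13 .\]
Then the space of $\omega$-compatible integrable complex structures is weakly contractible, and the natural map $\cM_u\to BG_u$ is a weak homotopy equivalence. In particular $\pi_k(G_u)\cong\pi_{k+1}(\cM_u)$ for all $k\ge 0$, and Samelson products correspond to Whitehead products.
\end{thm}

Since $2a_2\le1-c_1$, condition (A) holds whenever $c_2+\dots+c_n<2$. For $n\le8$ the theorem therefore covers every form except those with $c_1=\dots=c_7=\frac13$. For $n$ equal capacities $c$, condition (A) reads $(n+2)c<3$, whereas $K\cdot u<0$ reads $nc<3$.

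The moduli space of marked smooth cubic surfaces is aspherical \cite{ACT}. We thus settle the first case left open in \cite{LLW}; see also \cite{Se}.

\begin{cor}
For the monotone cubic surface, the Hamiltonian group is weakly contractible, and $\pi_0(G_u)$ is the fundamental group of the moduli space of marked smooth cubic surfaces.
\end{cor}

We make the Lie algebra explicit in the range that extends the generic case of \cite{AP} to all $n$. Let $R_n$ be the commutative $\Q$-algebra with generators $T$, $x_i$, $y_i$ ($2\le i\le n$) and $z_{ij}$ ($2\le i<j\le n$) of degree $2$, and with the following relations, in which $h<i<j$:
\begin{gather*}
x_i^2=x_j^2,\qquad y_i^2-Tx_i=y_j^2-Tx_j,\\
z_{ij}(x_i-x_j)=z_{ij}(y_i-y_j)=z_{ij}(z_{hi}-z_{hj})=0,\\
z_{ij}^2-\Big(2x_i+2y_i-\sum_{h<i}z_{hi}\Big)z_{ij}+(x_i+x_j)(y_i+y_j)-\sum_{h<i}z_{hi}z_{hj}=0 .
\end{gather*}
Let $\fg_n$ be the quadratic dual Lie algebra. It has $\binom{n+1}2$ generators of degree $1$, dual to those of $R_n$, and its relations are the annihilator of the relations of $R_n$.

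Write $a(I)=\sum_{i\in I}a_i$ and $\sigma_j=a_{j+1}+\dots+a_n$. Set $F=H-E_1$, $S_1=E_1$, $S_2=E_1-E_2$ and $S_{k+2}=S_k-F$. Let $N$ be the largest index for which $\lambda=u\cdot S_N$ is positive. If $\lambda>\sigma_2$, put $\varphi_3=1$. Otherwise let $I_0\subset\{3,\dots,n\}$ minimize $a(I)$ subject to $a(I)\ge\lambda$, and define, for $3\le i\le\max I_0$,
\[
\psi_i=\frac{1-(i-1)t}{1-it+t^2},\qquad
\varphi_i=\begin{cases}\psi_i& i=\max I_0,\\ \psi_i\,\varphi_{i+1}& i\notin I_0,\\ 1+t(\psi_i-1)(\varphi_{i+1}-1)&\text{otherwise.}\end{cases}
\]

\begin{thm}\label{lie}
Suppose that $c_1>c_2$ and that $a_i>\sigma_i$ for $2\le i<n$. Then $G_u$ is connected, and there is an exact sequence of graded Lie algebras
\[0\to\mathbb L(W)\to\pi_*(G_u)\otimes\Q\to\fg_n\to0,\]
where $\mathbb L(W)$ is free on a graded vector space with Poincar\'e series $w(t)=t^{2N-3}\big((1+t)\varphi_3-1\big)$. Consequently
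\[\sum_k\dim H_k(G_u;\Q)\,t^k=\frac{(1+t)^3}{(1-w(t))\prod_{i=3}^n(1-it+t^2)} .\]
\end{thm}

\begin{remark}
For $n=3$ we get $w=t^{2N-2}$ if $\lambda>a_3$, and $w=2t^{2N-2}+3t^{2N-1}+\cdots$ if $\lambda\le a_3$. The leading terms are the one or two extra generators of \cite[Theorem 1.1]{AP}. When there are two, they generate a free Lie algebra. This disagrees with case (S3) in the arXiv version of that theorem, where their products are stated to vanish.
\end{remark}

One would like Theorem~\ref{main} to hold with no hypothesis. This is false.

\begin{prop}\label{counter}
There is a symplectic form on $\X_{62}$ whose space of compatible integrable complex structures is not weakly contractible.
\end{prop}

We do not know whether $\delta>0$ suffices. For the excluded forms with $n\le8$, other than the monotone form on $\X_8$, we prove a weaker statement.

\begin{prop}\label{E7}
Suppose $c_7=\frac13$, and either $n=7$, or $n=8$ and $c_8<\frac13$. Then $\cM_u\to BG_u$ is an isomorphism on fundamental groups and on integral homology.
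\end{prop}

The idea of comparing almost complex structures with integrable ones is due to Abreu, Granja and Kitchloo \cite{AGK}. Blowing down a class of minimal area is also central in \cite{AP,LLW}. What is new here is that we never compute the homotopy type of an individual stratum. We carry a configuration of curves along the blow-downs, and we delete only loci of real codimension at least four.

\medskip
{\bf Organization of the paper:} Section~\ref{s:curves} collects facts about holomorphic curves. Theorems~\ref{main} and~\ref{lie} are proved in Sections~\ref{s:type} and~\ref{s:lie}, and the two propositions in Section~\ref{s:rest}. Appendix~\ref{appA} proves a numerical criterion for tameness, which replaces inflation. Appendix~\ref{appB} proves two lemmas on integrable structures.

\section{Symplectic forms on $\X_n$ and $J$--holomorphic curves}\label{s:curves}

\subsection{Spaces of almost complex structures}
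Let $Y$ be a rational $4$-manifold with canonical class $K$. Let $\cC$ be the set of classes of symplectic forms with canonical class $K$. It consists of the classes in the forward positive cone that are positive on all exceptional classes \cite{LL2}. For $w\in\cC$, let $\cA_w$ be the space of almost complex structures tamed by some form in class $w$, and put $\cA=\bigcup_w\cA_w$. A class is \emph{$J$-effective} if it is a sum of classes of irreducible $J$-curves. We write $\deg Z=-K\cdot Z$ and $g(Z)=1+\frac12(Z^2+K\cdot Z)$.

Besides positivity of intersections, adjunction, and the automatic regularity of embedded spheres of square $\ge-1$ \cite{MS}, we use the following results.

\begin{itemize}
\item[(F1)] The group $\Diff_h$ of homologically trivial diffeomorphisms acts transitively on the symplectic forms in class $u$. Hence the homotopy orbit space of $\cA_u$ is $BG_u$ \cite{Mc1,Mc2,ALLP}.
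\item[(F2)] If $A^2\ge K\cdot A$, then one of $A$ and $K-A$ has nonzero Seiberg--Witten invariant, and so is zero or $J$-effective for every $J\in\cA$ \cite{Ta,LL1}.
\item[(F3)] On $\X_n$, $n\ge2$, an exceptional class of minimal $w$-area is represented by an embedded sphere for every $J\in\cA_w$ \cite[Lemma 1.2]{Pi}. If $w$ is reduced and $n\ge3$, then $E_n$ is such a class \cite{KK}.
\item[(F4)] Gromov compactness holds when the almost complex structures converge only in $C^0$ \cite{IS}. In particular, it is a $C^0$-open condition on $J\in\cA$ that an exceptional class be represented by an embedded sphere.
\item[(F5)] Let $Y$ be $\X_1$ or $S^2\times S^2$, with fibre class $F$, and in the second case let $B$ be the class of the other factor. Let $\cR\subset\cA$ be the set where $F$ is represented by an embedded sphere. It is the union of the $\cA_w$, taken over $w\cdot B\ge w\cdot F$ in the second case. For $J\in\cR$, the $F$-curves form a smooth fibration depending continuously on $J$. There is either a unique section of negative square or a second ruling in class $B$ \cite{Gr,AM}. Each $\cA_w$ is weakly equivalent to its subspace of integrable structures \cite{AGK}.
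\end{itemize}

\subsection{Two numerical criteria}

\begin{lemma}\label{genus}
If $Z\neq0$ is $J$-effective for some $J\in\cA$ and $g(Z)\ge1$, then $w\cdot Z\ge-K\cdot w$ for all $w\in\overline\cC$. For $w\in\cC$, equality implies $Z=-K$.
\end{lemma}
\begin{proof}
Apply (F2) to $A=K+Z$. The class $K-A=-Z$ is not $J$-effective. So $A$ is zero or effective for every structure in $\cA$.
\end{proof}

\begin{prop}\label{NM}
Let $J\in\cA$ and $w\in\cC$. Then $J\in\cA_w$ if and only if $w$ is positive on every irreducible $J$-curve.
\end{prop}

For $n\le9$ this is due to Zhang \cite{Zh}. We prove it for all $n$ in Appendix~\ref{appA}.

We also use a finiteness property, which holds because $w^\perp$ is negative definite. Given a bound and a compact subset of $\cC$, only finitely many integral classes $C$ with $g(C)\ge0$ have $|w\cdot C|$ within the bound for some $w$ in that subset.

\section{The homotopy type of $G_u$}\label{s:type}

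\subsection{Good domains}
A collection of distinct embedded spheres is \emph{nodal} if its only singularities are transverse double points. For a list $A=(A_1,\dots,A_r)$ of classes, let $\cA(A)$ be the space of pairs $(J,D)$, where $J\in\cA$ and $D$ is a nodal collection of $J$-spheres representing $A$. We define $\cA_w(A)$ and $\cR(A)$ in the same way.

A \emph{domain} is a $\Diff_h$-invariant subset of $\cA(A)$ that is open when $J$ is given the $C^0$ topology. We also allow domains of triples $(J,D,p)$, where $p$ is a tuple of distinct points, each lying on exactly a prescribed set of components of $D$. Apart from this definition, all spaces carry the $C^\infty$ topology.

A space $\cU$ of such objects is \emph{good} if the inclusion $\cU^{\inte}\subset\cU$ of the part where $J$ is integrable is a weak equivalence. If forgetting some curves or points is a fibre bundle with nonempty fibres, then its total space is good exactly when its base is. The next two lemmas are proved in Appendix~\ref{appB}.

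\begin{lemma}[Blowing up]\label{blow}
Let $\widetilde Y$ be a blow-up of $Y$, and let $\widetilde\cU$ be a domain on $\widetilde Y$. Assume that throughout $\widetilde\cU$ the classes to be contracted are represented by embedded spheres, that their union with $D$ is nodal, and that each contains at most two nodes. Let $\cW$ be a domain of triples on $Y$. Suppose that blowing up identifies the members of $\cW$ that are integrable near $p$ with the members of $\widetilde\cU$ that are integrable near those spheres. Then $(\widetilde\cU,\widetilde\cU^{\inte})$ and $(\cW,\cW^{\inte})$ have weakly equivalent homotopy orbits. In particular, $\widetilde\cU$ is good if and only if $\cW$ is.

Moreover, a structure that is integrable near a point lies in $\cA_w$ if and only if its blow-up at that point lies in $\cA_{w-tE}$ for some $t>0$.
\end{lemma}

\begin{lemma}[Deletion]\label{del}
Let $\cU\subset\cA(A)$ be open. Let $\cZ\subset\cU$ be the locus where a class $C\notin A$ with $C^2\le-3$ is represented by an embedded sphere. Assume that $\cZ$ is closed in $\cU$, and that at its integrable points $D\cup C$ is nodal and $H^2(T_Y(-\log(D\cup C)))=0$. If $\cU$ and $\cZ$ are good, then so is $\cU\setminus\cZ$.
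\end{lemma}

\subsection{Admissible lists}
Assume (A) or (B) for the rest of this section. Put $e_j=E_j$ for $j\ge3$, and let $e_2$ be one of $E_2$, $F-E_2$ with area $a_2$. Let $Y_j=\X_j$ for $j\ge2$, and let $Y_1$ be the ruled surface obtained by contracting $e_2$. Let $u_j$ be the push-forward of $u$ to $Y_j$. Then $a_2\ge\dots\ge a_n$, and $e_j$ has minimal area among the exceptional classes of $Y_j$. Also $\cA_{u_1}\subset\cR$, and under either hypothesis
\begin{equation}\label{dj}
-K\cdot u_j=\delta+\sigma_j>a_j\qquad(j\ge2).
\end{equation}

The curves that we carry along are the images of curves of nonpositive area.

\begin{defn}
A list $A$ on $Y_j$ is \emph{admissible} if there are sets $I_\alpha\subset\{j+1,\dots,n\}$, no three of which have a common element, such that $|I_\alpha\cap I_\beta|\le A_\alpha\cdot A_\beta\le1$ for $\alpha\ne\beta$ and
\begin{equation}\label{adm}
u_j\cdot A_\alpha\le a(I_\alpha),\qquad \deg A_\alpha\le|I_\alpha|-1 .
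\end{equation}
\end{defn}

\begin{prop}\label{key}
If $A$ is admissible on $Y_j$, then $\cA_{u_j}(A)$ is good, and $H^2(T_Y(-\log D))=0$ at its integrable points.
\end{prop}

The proof is by induction on $j$. Tangencies and triple points are excluded by the next lemma. It applies because $g\geq1$ for the sum of two spheres with intersection number at least $2$, and for the sum of three spheres that meet pairwise (a \emph{triangle}).

\begin{lemma}\label{cycle}
Let $Z$ be a sum of $J$-curves on $Y_j$, of which $r$ carry sets $I_\alpha$ satisfying \eqref{adm} and the other $q$ are exceptional spheres of area at most $a_2$. Put $o=\sum|I_\alpha|-|\bigcup I_\alpha|$ and suppose that $g(Z)\ge1$. Under {\rm(A)} we have $q+o\ge3$. Under {\rm(B)} we have $q+o\ge r+1$, with equality only if $Z=-K$ and $\bigcup I_\alpha=\{j+1,\dots,8\}$.
\end{lemma}
\begin{proof}
Lemma~\ref{genus} with $w=u_j$ gives $\delta+\sigma_j\le u_j\cdot Z\le\sigma_j+(q+o)a_2$. Under (B) we may also take $w=-K$, which gives $9-j\le\deg Z\le|\bigcup I_\alpha|+o-r+q$.
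\end{proof}

\subsection{Ruled surfaces}

\begin{lemma}\label{base}
The following domains are good:
\begin{enumerate}
\item[(a)] $\cR(A)$, where $A$ is one section class, or two with intersection number at most $1$;
\item[(b)] $\cA(A)$ on $\CP^2$ or $\X_1$, where $A$ is $(2H)$ or consists of one to four copies of $H$;
\item[(c)] $\cA_{B+F}(A)$ on $S^2\times S^2$, where $A$ is one of $B+F$, $B+2F$, $2B+F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If the sections have square $0$, then $\cR(A)$ is a bundle over $\cA_{B+F}$, which is good by (F5). An elementary transformation blows up a point and contracts the proper transform of its fibre. Let the point range over a stratum of $(Y,D)$. Two applications of Lemma~\ref{blow}, to the domain on $\X_2$ where both fibre components are embedded, show that goodness is unchanged. A transformation at the node makes two sections disjoint. Further ones bring their squares to $0$.

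(b) Work first on $\CP^2$. Blowing up a point on the conic gives the sections $E_1$ and $2H-E_1$. Blowing up a point off one or two lines gives one or two sections $H$. These cases thus follow from (a). A third or fourth line is determined by its points on the first two, which may be any points other than nodes. So forgetting it is a bundle. On $\X_1$, the presence of $H$ or $2H$ forces the negative section to be $E_1$, and we apply Lemma~\ref{blow} to a point off $D$.

(c) Blow up a point of the curve and contract the two rulings through it. The result is a line in $\CP^2$ with two points off it, or a conic with one point on it and one off it. Apply Lemma~\ref{blow} and (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} for $j=1$]
On a Hirzebruch surface $H^2(T_Y)=0$. The only sphere with $H^1(N)\ne0$ is the negative section, and $H^1(T_Y)\to H^1(N)$ is onto. The vanishing now follows from
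\begin{equation}\label{log}
0\to T_Y(-\log D)\to T_Y\to\textstyle\bigoplus N_{D_\alpha}\to0 .
\end{equation}

Assume $\cA_{u_1}(A)\neq\emptyset$. By adjunction and positivity of intersections, each $A_\alpha$ is $F$, a section, $2H$, or $pB+F$ with $p\ge2$. On $S^2\times S^2$ we have $u_1\cdot A_\alpha\le\sigma_1<u_1\cdot(2B+2F)$, so $p=2$. If $u_1\cdot B=u_1\cdot F$, the same bound excludes $B+pF$ for $p\ge3$.

\emph{Case 1: $Y_1=\X_1$ and $A$ contains $H$ or $2H$.} Then $\cA_{u_1}(A)=\cA(A)$. Apart from $E_1$, which is determined by $J$, the list is $(2H)$ or consists of lines and fibres. We claim that it cannot contain four lines and a fifth line or fibre. Under (B), Lemma~\ref{cycle} already excludes three lines. Under (A), the total area of the five curves is at least $5-c_1$, and at most both $\sigma_1+10a_2$ and $2\sigma_1$. Since $\sigma_1=3-c_1-\delta$ and $10a_2<5\delta$, the first bound gives $\delta>\frac12$ and the second gives $\delta<\frac12$. This proves the claim.

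The nodes of at most three lines lie on distinct fibres. So forgetting the fibres is a bundle, and Lemma~\ref{base}(b) applies.

\emph{Case 2: $Y_1=S^2\times S^2$, and either $u_1\cdot B=u_1\cdot F$ or $A$ contains $B$ or $2B+F$.} Then $\cA_{u_1}(A)=\cA_{B+F}(A)$. The list consists of copies of $B$ and $F$ and at most one class from Lemma~\ref{base}(c). If there is such a class, the other curves correspond to arbitrary distinct points on its representative. In all cases forgetting the $B$-curves and $F$-curves is a bundle over a good domain.

\emph{Case 3: all other lists.} Now $A$ consists of fibres and of sections whose square is not $0$ or $1$. The squares of any two of these sections add up to $0$ or $2$. So there are at most two sections, and if there are two then one is negative. Forgetting the fibres is again a bundle, so we discard them.

If no section is present, use (F5). If a negative section is present, then $\cA_{u_1}(A)=\cR(A)$, and Lemma~\ref{base}(a) applies. Otherwise $A$ is a single section, and $\cA_{u_1}(A)$ is obtained from $\cR(A)$ by deleting the loci where there is a section $C$ with $u_1\cdot C\le0$. Such a section has $C^2\le-3$, and it meets $D$ at most once by Lemma~\ref{cycle}. There are therefore finitely many loci, each good by Lemma~\ref{base}(a). Delete them by Lemma~\ref{del}, starting with the most negative.
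\end{proof}

\subsection{The inductive step}\label{s:step}
Let $j\ge2$, and assume Proposition~\ref{key} for $j-1$. Write $E=e_j$ and $a=a_j$. Let $\cL$ be the finite set of exceptional classes of $Y_{j-1}$ of area $a$. By (F3), they are represented by embedded spheres throughout $\cA_{u_{j-1}}$ and $\cA_{u_j}$. (If $j=2$ and $\cL\neq\emptyset$, then $Y_1=\X_1$ and $c_1<\frac12$, so $E_1$ is the only negative section of positive area.)

Let $\cO$ be the set of $J\in\bigcup_{t>0}\cA_{u_{j-1}-tE}$ for which $E$ and all classes in $\cL$ are represented by embedded spheres. It is a domain, and it contains $\cA_{u_j}$.

\medskip
\emph{Step 1: the conclusions of Proposition~\ref{key} hold for $\cO(A)$.}
Let $A$ be admissible with $\cO(A)\ne\emptyset$. Apply Lemma~\ref{cycle} to
\[A_\alpha+E,\qquad A_\alpha+A_\beta+E,\qquad A_\alpha+A_\beta+A_\gamma+2E .\]
We find in turn that a member of $A$ other than $E$ meets $E$ at most once, that two members meeting $E$ are disjoint, and that at most two members meet $E$. So the images of the members other than $E$ form an admissible list $A'$ on $Y_{j-1}$, where $j$ is added to $I_\alpha$ when $A_\alpha\cdot E=1$.

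By Serre duality, $H^2(T_Y(-\log D))$ is dual to $H^0(\Omega^1(\log D)\otimes K)$. By Hartogs' theorem, this space injects into the corresponding one on $Y_{j-1}$, which is zero by induction.

Lemma~\ref{blow} compares $\cO(A)$ with a domain $\cW$ of triples $(J,D',p)$. Here $(J,D')\in\cA_{u_{j-1}}(A')$, and $p$ lies in a prescribed stratum of $(Y_{j-1},D')$ and off the $\cL$-curves. Suppose that the union of $D'$ with the $\cL$-curves is always nodal. Then $\cW\to\cA_{u_{j-1}}(A')$ is a bundle, by isotopy extension. Its fibres are nonempty, since $\cO(A)\neq\emptyset$ implies that no component through $p$ belongs to $\cL$. So $\cO(A)$ is good.

If the union is not always nodal, there is a pair with intersection number at least $2$, or a triangle, that involves an $\cL$-curve outside $D'$. Let $Z$ be its sum.

First suppose that $Z$ consists only of $\cL$-curves. Under (A), $u_{j-1}\cdot Z\le3a<\delta+\sigma_{j-1}$, contradicting Lemma~\ref{genus}. Under (B), the class $v=u_{j-1}+aK$ is nonnegative on all exceptional classes, so it lies in $\overline\cC$. As $v\cdot Z=0$, Lemma~\ref{genus} gives $-K\cdot v\le0$, and so $v=0$. Then $c_j=\frac13$, hence $j\le6$, and $3\ge\deg Z\ge10-j$ is a contradiction.

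So $Z$ contains a component of $D'$. By Lemma~\ref{cycle}, we are in case (B) and
\[Z=C'+L_1+L_2=-K,\]
where $L_1,L_2\in\cL$ and $C'\in A'$ carries the full set $\{j,\dots,8\}$. We treat this case directly.

The class $Q=L_1+L_2$ is nonnegative on all $J$-curves. Another member $A'_\beta$ of $A'$ would thus satisfy $|I_\beta|\le A'_\beta\cdot C'\le\deg A'_\beta\le|I_\beta|-1$. Hence $A=(C'-E)$. Since $v\cdot Q=Q^2=0$, we have $v=bQ$ with $b\ge0$, that is,
\begin{equation}\label{conic}
u_{j-1}=aC'+(a+b)Q .
\end{equation}
Choose a standard basis of $Y_{j-1}$ in which $Q=H-E_1$. The classes $E_i$ and $Q-E_i$, $2\le i<j$, belong to $\cL$. Contracting $E_2,\dots,E_{j-1},E$ therefore yields a conic in $\X_1$ with points $p_2,\dots,p_j$ on it that lie in distinct fibres.

Conversely, start from such data and blow up $p_2,\dots,p_{j-1}$. The class \eqref{conic} is positive on $C'$, because $\cA_{u_{j-1}}(A')\ne\emptyset$. It is positive on all other curves, because each fibre component meets $C'$. By Proposition~\ref{NM} we obtain a point of $\cA_{u_{j-1}}(A')$. An $\cL$-curve $L$ meeting $C'$ is a fibre component, since $L\cdot C'=1-L\cdot Q$. So $p_j$ avoids the $\cL$-curves.

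Lemma~\ref{blow} thus compares $\cO(A)$ with the space of these data. The ruling restricts on the conic to an open discrete map of degree two. This is a double cover with exactly two branch values, and these vary continuously. Lifting isotopies of the base shows that the covers form a locally trivial family. So forgetting the points is a bundle over $\cA(2H)$, which is good by Lemma~\ref{base}(b). This completes Step 1.

\medskip
\emph{Step 2: the curves to be removed.}
By Proposition~\ref{NM}, a structure $J\in\cO$ lies outside $\cA_{u_j}$ exactly when it has an irreducible curve $C$ with $u_j\cdot C\le0$. Call such curves and their classes \emph{bad}.

By Lemma~\ref{genus} and \eqref{dj}, applied to $C$ and to $C+E$, a bad curve is an embedded sphere with $C\cdot E\le1$. Since $J\in\cA_{u_{j-1}-tE}$ for some $t$, in fact
\[C\cdot E=1\qquad\text{and}\qquad 0<u_{j-1}\cdot C\le a .\]
So there are finitely many bad classes. A sphere of square $\ge-1$ has positive $u_j$-area. If $C^2=-2$, then $C+E$ is an exceptional class of $Y_{j-1}$ of area at most $a$. It belongs to $\cL$, which contradicts $C\cdot(C+E)=-1$. Hence $C^2\le-3$.

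Number the bad classes $C_1,\dots,C_m$ by increasing $u_j$-area. They all meet $E$ once, so their areas are in the same order for every $u_{j-1}-tE$. A reducible limit in $\cO$ of $C_i$-curves therefore contains a $C_h$-curve with $h<i$.

\medskip
\emph{Step 3: removing them.}
We may assume that $A$ contains no bad class, as otherwise $\cA_{u_j}(A)$ is empty. Let $S$ be a set of bad classes that are all represented at some point of $\cO(A)$. They satisfy \eqref{adm} with $I=\emptyset$. By Lemma~\ref{cycle}, a member of $S$ meets any other member of $A\cup S$ at most once, and it lies in no triangle, for which $o\le1$. So $A\cup S$ is admissible, and the locus in $\cO(A)$ where $S$ is represented is exactly $\cO(A\cup S)$.

Let $\cO_i\subset\cO$ be the open set where none of $C_1,\dots,C_i$ is represented. We claim that $\cO_i(A\cup S)$ is good for every $S\subset\{C_{i+1},\dots,C_m\}$. For $i=0$ this is Step 1. For $i>0$ we have
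\[\cO_i(A\cup S)=\cO_{i-1}(A\cup S)\setminus\cO_{i-1}(A\cup S\cup\{C_i\}).\]
The set removed is closed by Step 2, and Step 1 supplies the vanishing needed in Lemma~\ref{del}. This proves the claim by induction on $i$. Since $\cO_m=\cA_{u_j}$, Proposition~\ref{key} follows.\qed

\subsection{Proof of Theorem~\ref{main}}\label{s:model}
Taking $j=n$ and $A$ empty shows that $\cA_u^{\inte}\to\cA_u$ is a weak equivalence. On a rational surface, every taming class of an integrable structure is K\"ahler \cite{LZ}. Consider the space of K\"ahler pairs in class $u$. It maps to $\cA_u^{\inte}$ with convex fibres and, by Kodaira--Spencer stability, with local sections. By Moser's theorem, it also fibres over the space of symplectic forms in class $u$, which is equivalent to $\cA_u$. The fibre is the space of $\omega$-compatible integrable structures. This space is thus the homotopy fibre of $\cA_u^{\inte}\to\cA_u$, and it is weakly contractible.

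By (F1), it remains to describe the homotopy orbit space $\cM_u$ of $\cA_u^{\inte}$. Fix an odd $d\ge(1+c_1)/(1-c_1)$. Let $V_1$ be the space of $(d+2)\times d$ matrices of linear forms on $\CP^1$ that have rank $d$ everywhere. Let $\Gamma$ be $GL_2\times GL_d\times GL_{d+2}$ modulo the scalars acting trivially on $V_1$. The cokernels of these matrices are the globally generated bundles of rank $2$ and degree $d$, with their canonical resolutions. After projectivizing, $[V_1/\Gamma]$ is the stack of odd Hirzebruch surfaces of index at most $d$.

Inductively, let $V_{j+1}$ be the total space of the family of surfaces over $V_j$. It carries the family obtained by blowing up the tautological section. Let $V_u\subset V_n$ be the open set where $u$ is K\"ahler.

By (F3) and (F5), on each surface in $\cA_u^{\inte}$ the classes $E_n,\dots,E_2$ can be contracted in turn. The result is an odd Hirzebruch surface whose negative section has positive area, so its index is at most $d$. Now consider the pairs made of a point $v\in V_u$ and a diffeomorphism from $\X_n$ to the surface over $v$ that respects homology bases. They form a principal $\Diff_h$-bundle over $V_u$. They also form a principal $\Gamma$-bundle over $\cA_u^{\inte}$, since rulings and exceptional curves are stable under deformation. Hence $\cM_u\simeq E\Gamma\times_\Gamma V_u$.\qed

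\section{The Lie algebra $\pi_*(G_u)\otimes\Q$}\label{s:lie}

Assume the hypotheses of Theorem~\ref{lie}. Then $N\ge2$. Condition (A) holds, since $\delta>3-c_1-c_2-a_2\ge6a_2$. In this section coefficients are rational, and ``fibre'' means homotopy fibre.

\subsection{The limit at infinity}
Let $\cT_j$ be the homotopy type of the union over $d$ of the stacks $[V_j/\Gamma]$. It is simply connected, and $\cT_j\to\cT_{j-1}$ is a bundle with fibre $\X_{j-1}$.

\begin{prop}\label{infty}
$H^*(\cT_n)=R_n$ and $\pi_*(\Omega\cT_n)\otimes\Q=\fg_n$. The enveloping algebra of $\fg_n$ has Poincar\'e series $(1+t)^3\prod_{i=3}^n(1-it+t^2)^{-1}$.
\end{prop}
\begin{proof}
Contract $F-E_2$ instead of $E_2$. Then $\cT_n$ parametrizes even Hirzebruch surfaces together with successive centres $p_2,\dots,p_n$. Let $2x_i$ and $2y_i$ be the Chern classes of the tangent lines to the base and to the fibre at the image of $p_i$. By \cite{AB}, the cohomology of the stack of even Hirzebruch surfaces is a polynomial ring $\Q[T,X,Y]$, where $x_i^2=X$ and $y_i^2=Y+Tx_i$. Hence $H^*(\cT_2)=\Q[T,x_2,y_2]$, as in \cite{ALP}.

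Let $z_{ij}$ be the class of the divisor where $p_j$ lies over $p_i$. It arises from blowing up a diagonal whose class is $(x_i+x_j)(y_i+y_j)-\sum_{h<i}z_{hi}z_{hj}$ and whose normal bundle has first Chern class $2x_i+2y_i-\sum_{h<i}z_{hi}$. The blow-up formula gives the relations of $R_n$. Modulo classes from $\cT_{j-1}$, those with last index $j$ present $H^*(\X_{j-1})$. So the relations are complete, by Leray--Hirsch.

The Lie algebra of $\Omega\X_{i-1}$ has $i$ generators of degree $1$ and one quadratic relation, dual to the intersection form. Its enveloping algebra has series $(1-it+t^2)^{-1}$. The Lie algebra of $\Omega\cT_2$ is abelian on three generators of degree $1$. Suppose that the Lie algebra of $\Omega\cT_{i-1}$ is generated in degree $1$. As $\cT_i\to\cT_{i-1}$ is onto on $\pi_2$, its rational homotopy sequence is short exact. By induction and the Hochschild--Serre spectral sequence, the Lie algebra of $\Omega\cT_n$ has the stated series, with generators in degree $1$ and relations in degree $2$. These relations are the image of $H_4\to\mathrm{Sym}^2H_2$, which is the annihilator of the relations of $R_n$.
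\end{proof}

\subsection{Homotopy decomposition}
The space $\cT_2$ has one stratum for each negative section $S_k$. This stratum has complex codimension $k-1$ and is equivalent to $BT^2$. Let $\cT_j^k\subset\cT_j$ be the part lying over the first $k$ strata. All strata have even cohomology, so $H^*(\cT_2^k)$ is a quotient of $\Q[T,x_2,y_2]$ with series $(1-t^{2k})/(1-t^2)^3$. It therefore has a single relation, of degree $2k$ (compare \cite{ALP}). So the fibre $\Sigma_k$ of $\cT^k_n\to\cT_n$ is a rational $S^{2k-1}$.

Let $\cZ_3\subset\cT_n$ be the part lying over the $N$th stratum. The classes $x_2,y_2$ restrict to generators on that stratum. Hence $\cZ_3\to\cT_n$ is injective on rational homotopy, and its fibre is a rational circle. For a point of $\cZ_3$, let $s$ denote the proper transforms of $S_N$, and put $I=\{i\ge3:p_i\in s\}$.

\begin{lemma}
$\cM_u=\cT_n^{N-1}\cup O_3$, where $O_3\subset\cZ_3$ is defined by $a(I)<\lambda$.
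\end{lemma}
\begin{proof}
Clearly $\cM_u$ lies in this set. Conversely, take a point of $\cT^N_n\setminus\cM_u$, and let $j\ge3$ be the first index for which $u_j$ is not K\"ahler. In the notation of Section~\ref{s:step}, the set $\cL$ is empty, so the $j$th surface lies in $\cO$ and has a bad curve. The successive images of this curve are admissible. None of them is an $E_i$ with $i\geq 3$, because $a_i>\sigma_i$. So its image in $\X_2$ is a curve of area at most $\sigma_2<a_2$.

Every curve class on $\X_2$ is a nonnegative integer combination of $E_2$, $F-E_2$ and the negative section. Moreover $u\cdot S_k>a_2$ for $k<N$. So the image is $S_N$, and $a(I)\ge\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{lie}}
We use the following observation. Let $P'\to P$ be a map of simply connected spaces that is injective on rational homotopy, with fibre $\Psi$. The map $\Omega P\to\Psi$ is onto on homology, and its composite with $\Psi\to P'$ is null. So the Serre spectral sequence collapses for any fibration, or pair of fibrations, pulled back from $P'$ to $\Psi$. In particular, for any $O\to P'$, the Poincar\'e series of the fibre of $O\to P$ is the product of the series of the two fibres.

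Both $s\subset\X_{i-1}$ and $\X_{i-1}\setminus s\subset\X_{i-1}$ are injective on rational homotopy. Indeed, the complement is simply connected and is rationally a wedge of $i-1$ two-spheres. Since $s^2\ne0$, the algebra $H_*(\Omega\X_{i-1})$ is obtained from the tensor algebra $U$ of $s^\perp$ by adjoining the class $z$ of $s$ with a relation $z^2=q$, where $0\ne q\in U$. It acts on $U\oplus U$, with $z$ acting by $\left(\begin{smallmatrix}0&q\\1&0\end{smallmatrix}\right)$. So $U$ embeds and $z^2\ne0$. Dividing the series of the loop spaces, we find that the fibres of the two inclusions have series $(\psi_i-1)/t$ and $\psi_i$.

We claim that the fibre of $O_3\to\cZ_3$ has series $\varphi_3$. This is clear if $\lambda>\sigma_2$. Otherwise, since $a_i>\sigma_i$, the condition $a(I)<\lambda$ says that the first index at which $I$ and $I_0$ differ exists and belongs to $I_0$. Let $\cZ_i\subset\cZ_3$ be the locus where $I$ and $I_0$ agree below $i$, and let $O_i=O_3\cap\cZ_i$. Split $\cZ_i$ into the open set $\cZ_i'$ where $p_i\notin s$ and the smooth divisor $\cZ_i''$ where $p_i\in s$.

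These spaces are towers of bundles over $BT^2$ whose fibres are simply connected and have Lie algebras generated in degree $1$. Their rational homotopy sequences are thus short exact. So both inclusions into $\cZ_i$ are injective on rational homotopy, with the fibres just computed. There are three cases.
\begin{itemize}
\item If $i=\max I_0$, then $O_i=\cZ_i'$, and the fibre of $O_i\to\cZ_i$ has series $\psi_i$.
\item If $i\notin I_0$, then $O_i=O_{i+1}\subset\cZ_{i+1}=\cZ_i'$, and the series is $\psi_i\varphi_{i+1}$.
\item Otherwise $O_i=\cZ_i'\cup O_{i+1}$ and $\cZ_{i+1}=\cZ_i''$. The Thom isomorphism gives $t(\varphi_i-1)=t^2\cdot\frac{\psi_i-1}t\cdot t(\varphi_{i+1}-1)$.
\end{itemize}
This proves the claim. So the fibre $\Phi$ of $O_3\to\cT_n$ has series $(1+t)\varphi_3$.

The fibre $\mathcal F$ of $\cM_u\to\cT_n$ is the homotopy pushout of $\Sigma_{N-1}\leftarrow S(\nu)\to\Phi$, where $\nu$ is the pullback of the normal bundle of $\cZ_3$. Each sphere of $S(\nu)$ generates $H_{2N-3}(\Sigma_{N-1})$, because this group dies in $\Sigma_N$. Hence $S(\nu)\to\Sigma_{N-1}\times\Phi$ is a rational homology equivalence, and so is the map from $\mathcal F$ to the join $\Sigma_{N-1}*\Phi$.

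The complement of $\cM_u$ in $\cT_n$ has complex codimension at least $2$, so $\mathcal F$ is $2$-connected. It is therefore rationally a wedge of spheres, with reduced series $t^{2N-2}((1+t)\varphi_3-1)$, and $\pi_*(\Omega\mathcal F)\otimes\Q=\mathbb L(W)$. Since $\fg_n$ is generated in degree $1$, the rational homotopy sequence of $\mathcal F\to\cM_u\to\cT_n$ is short exact. Theorem~\ref{main}, Proposition~\ref{infty} and the Milnor--Moore theorem finish the proof.\qed

\section{Remaining cases}\label{s:rest}

\subsection{Proof of Proposition~\ref{E7}}
Inequality \eqref{dj} still holds, so Step 2 of Section~\ref{s:step} applies with $j=n$. As $u_{n-1}=-K/3$, a bad curve would have $\deg C+1>0$, which contradicts $C^2\le-3$. So $\cA_u=\cO$.

For $n=8$, the set $\cL$ is empty. Lemma~\ref{blow} then presents both homotopy orbit spaces as homologically trivial $\X_7$-bundles over those for $n=7$. So let $n=7$. By Lemma~\ref{blow}, it suffices to study $\cW^{\inte}\subset\cW$, where $\cW\subset\cB\times\X_6$ is the complement of the $27$ lines and $\cB=\cA_{u_6}$. The space $\cB$ is good by Proposition~\ref{key}.

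\emph{Homology.} For a triangle of lines $\tau=(C',L_1,L_2)$, let $\cB_\tau\subset\cB$ be the set where they are not concurrent. As after \eqref{conic}, $\cB$ corresponds to conics in $\X_1$ with five points in distinct fibres. The lines of $\tau$ are concurrent exactly when one specified point is a ramification point of the double cover. Excluding this still leaves a bundle over $\cA(2H)$, so $\cB_\tau$ is good.

For a nonempty set $\Lambda$ of lines, let $U_\Lambda\subset\cB\times\X_6$ be the complement of their common intersection. No four lines meet pairwise. So $U_\Lambda$ is a bundle over $\cB$ unless $\Lambda$ is a triangle $\tau$. In that case it is the union of $U_{\{L_1,L_2\}}$ and $\cB_\tau\times\X_6$, whose intersection is a bundle over $\cB_\tau$. Thus every union of the $27$ sets $U_{\{L\}}$ has the homology of its integrable part. By Mayer--Vietoris and induction, the same holds for their intersection $\cW$.

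\emph{Fundamental groups.} Remove from $\cB$ the structures with two or more triple points. They have real codimension $4$ in $\cB$, by transversality of evaluation maps. They have real codimension at least $4$ in $\cB^{\inte}$, since a general cubic surface with an Eckardt point has only one. The removal changes neither $\pi_1$ and $\pi_2$ of the bases nor $\pi_1$ of the total spaces.

Near a structure with one triple point, the family of lines is trivial outside a ball. Inside the ball it has smooth coordinates in which it reads $xy(x+y-t)=0$, where $t$ is a submersion to $\C$ on both $\cB$ and $\cB^{\inte}$. The complement of this hypersurface in $\C^3$ is $(\C^*)^3$, and each slice $t\ne0$ includes in it by an isomorphism on $\pi_1$. By van Kampen's theorem, the part of $\cW$ over any small product neighbourhood has the fundamental group $\Pi$ of a general fibre.

These local fundamental groupoids are therefore locally constant over the base. For each component we obtain an exact sequence
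\[\pi_2\cB\to\Pi\to\pi_1\cW\to\pi_1\cB\to1,\]
together with a compatible one for the integrable parts. Since $\cB$ is good, $\cW^{\inte}\to\cW$ is bijective on $\pi_0$ and $\pi_1$. Both conclusions pass to homotopy orbits.\qed

\subsection{Proof of Proposition~\ref{counter}}
Take a general Pappus arrangement of nine lines, and push one line off one triple point by a small local isotopy. The nine resulting spheres have $8$ triple points and $12$ double points. They are holomorphic for a tame structure that is standard near these points. By Pappus' theorem, no complex arrangement has these incidences; compare \cite{RS}.

Blow up the $20$ multiple points and $42$ further points, so that each line contains ten. We obtain a structure $J_0$ on $\X_{62}$ with disjoint spheres $C_1,\dots,C_9$ of square $-9$. The class $u_0=H-\frac1{10}\sum E_i$ is reduced and has positive square, so it lies in $\cC$. If $m_i$ lines pass through the $i$th point, then
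\[10u_0=H+\sum C_\alpha+\sum(m_i-1)E_i .\]
So $u_0$ vanishes on the $C_\alpha$ and is positive on all other irreducible $J_0$-curves. By the finiteness property of Section~\ref{s:curves}, this persists after a small generic perturbation of $u_0$ orthogonal to the $C_\alpha$. Every integral class orthogonal to $u_0$ is then $\sum k_\alpha C_\alpha$ with integers $k_\alpha$. The adjunction inequality $\sum(7k_\alpha-9k_\alpha^2)\ge-2$ shows that the $C_\alpha$ are the only such classes of irreducible curves.

For $I\subset\{1,\dots,9\}$, choose $u_I$ very close to $u_0$, negative on $C_\alpha$ for $\alpha\in I$ and positive on the others. By Proposition~\ref{NM}, $\cA_{u_I}$ is the subset of $\cA_{u_\emptyset}$ where no $C_\alpha$ with $\alpha\in I$ is represented. Let $\cZ\subset\cA_{u_\emptyset}$ be the locus where all nine are represented. It is a closed submanifold of finite codimension, and it contains $J_0$.

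The locus $\cZ$ has no integrable point. Indeed, $u_\emptyset$ is reduced after reordering, with $c_1<\frac12$. As in Section~\ref{s:model}, such a point would be an iterated blow-up of $\CP^2$, and the $C_\alpha$ would descend to the forbidden arrangement.

Suppose that all the $\cA_{u_I}$ were good. By Mayer--Vietoris, $\cA_{u_\emptyset}\setminus\cZ$ would have the homology of its integrable part $\cA^{\inte}_{u_\emptyset}$. Then $H_*(\cA_{u_\emptyset},\cA_{u_\emptyset}\setminus\cZ)=0$, contradicting the Thom isomorphism. So some $\cA_{u_I}$ is not good, and the first paragraph of Section~\ref{s:model} gives the result.\qed

\appendix

\section{A numerical criterion for tameness}\label{appA}

We prove Proposition~\ref{NM} using Sullivan's duality \cite{Su}. (The preprint \cite{OA} shows that tame structures are compatible, and describes the compatible cone by positivity against taming classes. We do not use it.)

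Fix a metric for which $J$ is orthogonal. A \emph{positive current} has the form $\Theta(\beta)=\int\beta(\xi)\,dm$, where $m$ is a positive measure on the bundle of $J$-complex lines $\xi$, viewed as unit bivectors. By the Hahn--Banach theorem, $w$ contains a taming form provided that $w\cdot\Theta>0$ for every nonzero closed positive current $\Theta$.

We claim that $\Theta\cdot C\ge0$ whenever $\Theta$ is closed and positive and gives no mass to the irreducible curve $C$. Choose diffeomorphisms $\phi_s$, $s\in\R^k$, such that $\phi_0=\mathrm{id}$ and $s\mapsto\phi_s(x)$ is a submersion at $0$ for every $x$. Average the currents $\phi_s(C)$ against a nonnegative bump function rescaled to $|s|\le\epsilon$. This gives a smooth closed form $\tau_\epsilon$, dual to $C$ and supported within distance $O(\epsilon)$ of $C$.

At a point $x$, the number $\tau_\epsilon(\xi)$ is an integral of $\xi\wedge\eta$ over the tangent planes $\eta$ of those $\phi_s(C)$ that pass through $x$. The measure is positive. Its mass is $O(\epsilon^{-4})$ times the area of $C$ in a ball of radius $O(\epsilon)$, hence $O(\epsilon^{-2})$. In terms of self-dual and anti-self-dual parts,
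\[\xi\wedge\eta=\tfrac12\big(|\xi^--\eta^-|^2-|\xi^+-\eta^+|^2\big).\]
All complex lines at $x$ have the same self-dual part, and $\eta$ is within $O(\epsilon)$ of a complex line. So $\xi\wedge\eta\ge-O(\epsilon^2)$, and $\tau_\epsilon(\xi)\ge-M$ with $M$ independent of $\epsilon$. The mass of $\Theta$ on the support of $\tau_\epsilon$ tends to $0$, which proves the claim.

Now let $\omega$ tame $J$, and let $w$ be positive on all $J$-curves. For small $\epsilon>0$, the class $w-\epsilon[\omega]$ is a positive combination of integral classes in the forward positive cone. By (F2), large multiples of these are $J$-effective. So $w=\epsilon[\omega]+\sum t_iC_i$ with $t_i>0$ and $C_i$ irreducible.

By Elkhadhra's theorem \cite[Lemma 1 and Theorem 2]{El}, the restriction of a closed positive current to an irreducible $J$-curve is a nonnegative multiple of the current of integration. Thus $\Theta=\sum m_iC_i+\Theta'$, where $m_i\geq0$ and $\Theta'$ is closed and positive with no mass on any $C_i$. For $\Theta\neq0$ we obtain
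\[w\cdot\Theta=\sum m_i\,w\cdot C_i+\epsilon\,\Theta'(\omega)+\sum t_i\,C_i\cdot\Theta'>0 .\]
So $J\in\cA_w$. The converse is clear.\qed

\section{Integrable complex structures}\label{appB}

\begin{proof}[Proof of Lemma~\ref{blow}]
The homotopy orbit space of a domain classifies families over compact polyhedra, that is, $\Diff_h$-bundles with a member of the domain on each fibre. We describe the argument for one point $p$ and one sphere $E$; several are treated simultaneously.

A \emph{standard} family for $\cW$ comes with a fibrewise holomorphic identification of a neighbourhood of $p$ with a neighbourhood of the zero section in a complex vector bundle of rank two, under which the branches of $D$ become line subbundles. For $\widetilde\cU$ we use the blow-up of the zero section instead. By hypothesis, blowing up and blowing down are inverse operations on standard families, and they preserve integrability. The blown-down fibres are copies of $Y$ with the right homology basis, because $\Diff_h$ acts transitively on symplectic exceptional spheres in given classes \cite{Mc1}.

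It therefore suffices to prove two statements about a family that is standard over a subpolyhedron. It can be deformed, relative to that subpolyhedron, to a standard family. If it is integrable, no deformation is needed.

In the integrable case the vector bundle is $T_pY$, respectively $H^0(N_E^*)^*$. Consider the holomorphic germs of maps to it that have the identity as leading term and send the branches into the corresponding lines. They form a convex set. They exist locally in the parameter, by the Newlander--Nirenberg theorem with parameters and the stability of exceptional curves, since there are at most two branches. A partition of unity in the parameter gives the identification.

In the general case, make three choices on each fibre: a holomorphic structure on $N_E$; a $J$-invariant complement to $TE$ that contains the tangent lines of the branches; and a tubular neighbourhood with this derivative in which the branches are fibres. Each choice is contractible, so it extends from the subpolyhedron. We obtain a standard structure $J_0$ near $E$ that equals $J$ along $E$ and preserves $TD$. Near $p$ the construction is the same, using a chart.

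Let $\chi$ be a cut-off function equal to $1$ near $E$ or $p$. Deform $J$ through
\[M_t(-M_t^2)^{-1/2},\qquad M_t=(1-t\chi)J+t\chi J_0 .\]
These structures preserve $TD$ and $TE$, and they do not move where $J=J_0$. If the support of $\chi$ is small, they are uniformly $C^0$-close to $J$, so they stay in the domain.

For the last assertion, the pullback of a taming form, corrected by a small multiple of a curvature form of $\mathcal O(-E)$, tames the blow-up. Conversely, a taming form on the blow-up pushes forward to a closed current in class $w$ that is smooth away from $p$ and uniformly positive on complex lines. In a holomorphic chart, write it as $d\alpha$ with $\alpha$ smooth away from $p$, and replace $\alpha$ near $p$ by a mollification. Convolution preserves positivity, and the error caused by cutting off tends to $0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{del}]
Fix a point of $\cZ$. The components of $D$ of square $\ge-1$ are regular, so they only contribute a Euclidean factor to the local structure of $\cA(A)$. Each other component $C'$ of $D\cup C$ persists exactly on the zero set of a smooth obstruction map $\kappa_{C'}$, defined near $J$ and with values in a space of real dimension $-2(C')^2-2$. Together these maps form a submersion on $\cA$; see \cite[Proposition 6.2.7]{MS} and \cite[Appendix B]{AP}.

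Suppose that $J$ is integrable. Since $H^2(T_Y)=0$, Kuranishi's theorem \cite{Ku} parametrizes the nearby integrable structures by an open subset of the product of $H^1(T_Y)$ with a space of vector fields. On $H^1(T_Y)$, the derivative of $(\kappa_{C'})$ is the natural map to $\bigoplus H^1(N_{C'})$ \cite[Section 2]{AGK}. This map is onto, by \eqref{log} and the hypothesis.

So both $(\cU,\cZ)$ and $(\cU^{\inte},\cZ^{\inte})$ are locally products with $(\R^k,0)$, where $k=-2C^2-2\ge4$, and $\kappa_C$ is a normal coordinate for both. Deleting $\cZ$ thus changes neither components nor fundamental groups. In particular, every local system on $\cU\setminus\cZ$ extends to $\cU$. By the Thom isomorphism and the five lemma, $\cU^{\inte}\setminus\cZ^{\inte}\to\cU\setminus\cZ$ is an isomorphism on cohomology with all local coefficients. It is bijective on $\pi_0$ and $\pi_1$, so it is a weak equivalence.
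\end{proof}

\end{document}
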